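# A (1.5 + ε)-Approximation for Weighted Biconnectivity Augmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a connected graph and a set of links with nonnegative costs, Weighted Biconnectivity Augmentation asks for a cheapest set of links whose addition makes the graph 2-vertex-connected. Frederickson and JáJá gave a 2-approximation in 1981. We give a deterministic $(1.5+\varepsilon)$-approximation. This also improves the best ratio for unit costs, and it holds when the augmentation may use Steiner vertices. The proof builds on the hyper-link method that Ravi, Zhang and Zlatin developed for Steiner tree augmentation.

## 1. Introduction

In **Weighted Biconnectivity Augmentation** (WBA) we are given a connected graph $G$ and a set $L$ of links with nonnegative costs. We seek a cheapest $F\subseteq L$ such that $G+F$ is 2-vertex-connected. The problem goes back to Eswaran and Tarjan [ET76]. It is also called weighted 1-node-connectivity augmentation or weighted block-tree augmentation, and it is APX-hard [KKL04].

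### Previous results

Frederickson and JáJá [FJ81] gave a 2-approximation for WBA, and Khuller and Thurimella [KT93] gave a faster one. Ratio 2 also holds with Steiner vertices [FJW06]. To our knowledge, no ratio below 2 was known for general costs.

For unit costs, Nutov [N24] obtained 1.91. Angelidakis, Hyatt-Denesik and Sanità [AHS23] improved this to 1.892, and Hyatt-Denesik, Jabal Ameli and Sanità [HJS23] to 1.8596.

More is known for *edge* connectivity. Building on Cohen and Nutov [CN13], Traub and Zenklusen obtained $1.5+\varepsilon$ for weighted tree augmentation [TZ21, TZ22] and for weighted edge-connectivity augmentation [TZ23]. Ravi, Zhang and Zlatin [RZZ23] obtained $1.5+\varepsilon$ for tree augmentation with Steiner vertices; see [HZ23] for extensions. Cohen-Addad, Drygala, Klein and Svensson [CDKS26] recently reached 1.49 for weighted tree augmentation. None of these results handles vertex failures.

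### New results

**Theorem 1.** For every fixed $\varepsilon>0$, WBA has a deterministic polynomial-time $(1.5+\varepsilon)$-approximation algorithm.

We prove this for a more general problem. Its input consists of:

- a connected graph $G$ on a set $R$ of at least two *terminals*;
- a set $S$ of *Steiner vertices*, disjoint from $R$;
- links $L$ on $R\cup S$, with costs $w:L\to\mathbb Z_{\ge0}$;
- a set $Z$ of vertices and edges of $G$ that may fail.

A set $F\subseteq L$ is *feasible* if, for each $z\in Z$, all terminals other than $z$ lie in one component of $(G+F)-z$. The failure of a link or a Steiner vertex is harmless because $G$ is connected. We assume that $L$ is feasible and write OPT for the minimum cost of a feasible set.

**Theorem 2.** For every fixed $\varepsilon>0$, a feasible set of cost at most $(1.5+\varepsilon)\mathrm{OPT}$ can be computed in deterministic polynomial time.

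Theorem 1 is the case $S=\emptyset$, $Z=R$. The case $Z=E(G)$ is the main theorem of [RZZ23].

### Approach

The key idea of [RZZ23] is to treat a connected piece of a solution as a single *hyper-link* that covers a subtree. The decomposition into thin parts from [TZ21] extends to hyper-links, and hyper-links can be restricted to constant size at a small loss.

Vertex failures add a difficulty. At each cut vertex $v$, the links must *connect* all components of $G-v$. When $G$ is a star, this is already the minimum spanning tree problem. Replacing one link may then require a long chain of links through the same vertex, and such a chain is not thin. We resolve this in three steps.

1. We add *virtual links*, priced at bottleneck distance, between the components of $G-v$. A virtual link cannot be bought at this price on its own. Within a complete solution, however, all virtual links can be replaced by real ones at no extra cost (Lemma 6).
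2. We group the optimal links with a common apex into connected *bundles* and treat each bundle as one hyper-link in an auxiliary tree. There the connectivity requirement becomes a covering requirement, so the hyper-link decomposition applies (Lemmas 10 and 11).
3. Using virtual links, we split each bundle into constant-size clusters at a small loss (Lemma 12).

The local search uses the potential of [TZ22] and the Euler-tour witness sets of [RZZ23]. Its removal rule is modelled on that of [TZ23]. Viewing the problem as one of connecting tree edges follows [N24, AHS23].

**Constants.** Assume $\varepsilon\le1$ and set
$$\eta=\varepsilon/10,\qquad k=\lceil1/\eta\rceil,\qquad g=2^k,\qquad \Lambda=\lceil e^{4g/\eta}\rceil,$$
$$\gamma=12g^2\Lambda,\qquad \kappa=\gamma(2k+2k\gamma g+1).$$

**Results used without proof.**

- *Borchers and Du [BD97].* Let $Q$ be a tree with nonnegative edge costs and leaf set $X$. There are subtrees of $Q$ of total cost at most $(1+1/k)w(Q)$, each with between 2 and $2^k$ leaves, all in $X$, whose leaf sets form a connected hypergraph on $X$.
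- *Dreyfus and Wagner [DW71].* A minimum Steiner tree on a constant number of terminals can be found in polynomial time.

## 2. Hyper-links and virtual links

Let $T$ be the tree whose vertices are the terminals and the blocks of $G$, with each terminal adjacent to the blocks containing it. Bridges count as blocks. All leaves of $T$ are terminals. Unless stated otherwise, *edge* means an edge of $T$.

Root $T$ at a leaf $r$, and let $\rho$ be the edge at $r$. Let $\delta(v)$ be the set of edges at $v$. For $v\ne r$, let $e_v$ be the edge from $v$ toward $r$. The edges from $v$ away from $r$ are its *child edges*, and they are *siblings* of each other. If $c$ is a child edge at $v\neq r$, its *parent* is $p(c)=e_v$.

An internal vertex $v$ of $T$ is *critical* if it is a terminal in $Z$ or a bridge in $Z$. The other members of $Z$ do not disconnect $G$. For critical $v$, the components of $G-v$ correspond to the branches of $T$ at $v$, and we identify them with the edges of $\delta(v)$.

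A *full component* on $X\subseteq R$ is a tree of links whose leaf set is $X$ and whose other vertices are Steiner vertices. Let $T[X]$ be the minimal subtree of $T$ containing $X$.

Suppose that $2\le|X|\le g$, that $X$ is exactly the leaf set of $T[X]$, and that a full component on $X$ exists. For each such $X$ we create a **real hyper-link** $h$ with subtree $T_h=T[X]$. We store a cheapest full component on $X$ with $h$ and let $w(h)$ be its cost.

This takes polynomial time. Apart from the case of a single link, guess the link at each terminal of $X$ and connect the Steiner ends inside $S$ using [DW71]. If $S=\emptyset$, the real hyper-links are simply links.

For a set $K$ of hyper-links, let $H_v(K)$ be the hypergraph on $\delta(v)$ with hyperedges $E(T_h)\cap\delta(v)$, $h\in K$.

**Lemma 3.** There is a set $K$ of real hyper-links with $w(K)\le(1+\eta)\mathrm{OPT}$ such that $H_v(K)$ is connected for every critical $v$.

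*Proof.* Split an optimal solution at the terminals. Each resulting part $Q$ is either a link between two terminals, or a connected set of Steiner vertices with its incident links. Let $X_Q$ be the set of terminals of $Q$, and ignore parts with $|X_Q|\le1$.

Let $v$ be critical. A path avoiding $v$ can move between two branches at $v$ only through a part that has terminals in both. Hence the sets $E(T[X_Q])\cap\delta(v)$ form a connected hypergraph on $\delta(v)$.

Let $X'_Q$ be the leaf set of $T[X_Q]$. Then $Q$ contains a full component on $X'_Q$. Apply [BD97] to it, obtaining full components on sets $X_1,X_2,\ldots\subseteq X'_Q$. Each $X_i$ is the leaf set of $T[X_i]$, so it defines a real hyper-link. Let $K$ consist of these hyper-links, over all $Q$. The cost bound follows.

If $T[X_Q]$ has at least two edges at $v$, then $v\notin X'_Q$. Map each member of $X'_Q$ to its branch at $v$. The sets $X_i$ form a connected hypergraph on $X'_Q$, so their hyper-links connect all of $E(T[X_Q])\cap\delta(v)$. ∎

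For each internal vertex $v$ and distinct $a,b\in\delta(v)$, we add a **virtual link at $v$**. This is a hyper-link whose subtree consists of the two edges $a$ and $b$. Its cost $d_v(a,b)$ is 0 if $v$ is not critical. If $v$ is critical, $d_v(a,b)$ is the least $\theta$ such that the real hyper-links of cost at most $\theta$ connect $a$ and $b$ in $H_v$. By Lemma 3 this is finite, and hence at most $w(L)$.

Let $\mathcal H$ be the set of all real hyper-links and virtual links. It has polynomial size. Each $T_h$ has at most $g$ edges at any vertex.

**Lemma 4.** If distinct edges $a,b$ are connected in $H_v(K)$ and every member of $K\subseteq\mathcal H$ costs at most $\theta$, then $d_v(a,b)\le\theta$.

*Proof.* We may assume that $v$ is critical. A virtual link at another vertex contains at most one edge of $\delta(v)$, so it connects nothing in $H_v$. The two edges of a virtual link of $K$ at $v$ are connected by real hyper-links of cost at most $\theta$. ∎

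Let $O$ consist of the set from Lemma 3 and all virtual links at noncritical vertices. Then
$$w(O)\le(1+\eta)\mathrm{OPT},\qquad H_v(O)\text{ is connected for every internal }v.\tag{1}$$
The set $O$ is used only in the analysis.

## 3. The local search

### 3.1 Hooks and states

A **hook** is a sequence of edges $u=(c_1,\dots,c_m;a)$, with $m\ge1$, such that $c_{i+1}=p(c_i)$ for $i<m$ and $a$ is the parent or a sibling of $c_m$. Its *body* is $\{c_1,\dots,c_m\}$, and its *arcs* are $c_1\to\cdots\to c_m\to a$. To *truncate* $u$ is to replace it by $(c_1,\dots,c_j;c_{j+1})$ for some $1\le j<m$.

A family of hooks is *rooted* if every edge $c\ne\rho$ can reach $p(c)$ along its arcs. Arcs never descend, so such a path stays among $c$, its siblings and $p(c)$.

**Lemma 5.** In polynomial time, we can delete and truncate hooks of a rooted family so that it stays rooted and its bodies partition $E(T)\setminus\{\rho\}$.

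*Proof.* For $c\ne\rho$, let $c\to\sigma(c)$ be the first arc of a shortest directed path from $c$ to $p(c)$. These arcs alone lead every $c$ to $p(c)$. Also, $\sigma(c)=p(c)$ whenever the arc $c\to p(c)$ is present.

Assign the edges $c\ne\rho$ to hooks from the top down. If $p(c)$ was assigned to a hook whose body contains $c$, assign $c$ to the same hook. Otherwise assign $c$ to any hook with the arc $c\to\sigma(c)$. In both cases the chosen hook has the arc $c\to\sigma(c)$.

A hook that receives an edge also receives all lower edges of its body. Truncate each hook to the edges it received, and delete it if it received none. The remaining arcs are exactly the arcs $c\to\sigma(c)$. ∎

We regard a virtual link as a full component consisting of one link, which joins the two leaves of its subtree. A *route* is either a single virtual link, or a path of links between two terminals whose interior vertices are Steiner vertices. Its *trace* is the path of $T$ between its ends.

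A **state** consists of:

- a multiset $F$ of links and virtual links, with copies treated as distinct;
- a rooted family $U$ of hooks whose bodies partition $E(T)\setminus\{\rho\}$;
- for each $u=(c_1,\dots,c_m;a)\in U$, a route $\pi_u\subseteq F$ whose trace contains $c_1,\dots,c_m,a$.

We require that $n_f:=|\{u\in U:f\in\pi_u\}|$ is 1 or 2 for every $f\in F$.

**Lemma 6.** From a state we can compute, in polynomial time, a feasible set of links of cost at most $w(F)$.

*Proof.* Buy the real links in $F$. We maintain the following invariant for every critical $v$: the branches at $v$ are connected by paths of bought links that avoid $v$, together with the remaining virtual links at $v$. Here a virtual link $\{a,b\}$ joins branches $a$ and $b$.

The invariant holds initially. Since $U$ is rooted, its arcs inside $\delta(v)$ connect $\delta(v)$. For each such arc $c\to c'$, both edges lie on the trace of one route. Either this route is the virtual link $\{c,c'\}$, or it is a path of bought links that avoids $v$ and has its ends in branches $c$ and $c'$.

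Now delete the virtual links one at a time. Suppose that deleting $\{a,b\}$ at $v$ breaks the invariant. Then $\delta(v)$ falls into exactly two classes, one containing $a$ and the other $b$. By the definition of $d_v$, some real hyper-link $h$ with $w(h)\le d_v(a,b)$ contains an edge of each class. Then $v$ is not a leaf of $T_h$. So the full component of $h$ avoids $v$ and has terminals in branches of both classes. Buying it restores the invariant.

When no virtual link remains, the bought links are feasible. Each purchase cost at most as much as the virtual link it replaced. ∎

Put $\varphi(0)=0$, $\varphi(1)=1$ and $\varphi(2)=3/2$. Define
$$\Phi=\sum_{f\in F}\varphi(n_f)\,w(f),\qquad \bar w(u)=\sum_{f\in\pi_u}\frac{w(f)}{n_f}.$$
Then $\bar w(U)=w(F)$ and $w(F)\le\Phi\le\frac32w(F)$.

### 3.2 Moves

In a state, each edge $c\ne\rho$ has exactly one outgoing arc. The arcs inside $\delta(v)$ therefore form a tree directed toward $e_v$. For each internal $v$, fix a linear order on $\delta(v)$ with two properties:

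- **(O1)** $e_v$ is first, and every child edge comes after the head of its arc.
- **(O2)** If one body contains both $e_v$ and a child edge $c$ at $v$, then $c$ is second.

Such an order exists because there is at most one edge $c$ as in (O2), and its arc leads to $e_v$.

A set $K\subseteq\mathcal H$ **serves** a child edge $c$ at $v$ if $c$ is connected in $H_v(K)$ to an earlier edge. Let $\operatorname{drop}(K)$ be the set of hooks $u\in U$ such that $K$ serves every edge in the body of $u$. Define
$$\operatorname{gain}(K)=\bar w(\operatorname{drop}(K))-\tfrac32w(K).$$

**Lemma 7.** Given a state and $K\subseteq\mathcal H$, we can compute in polynomial time a state of potential at most $\Phi-\operatorname{gain}(K)$.

*Proof.* For each $h\in K$, add a fresh copy of its full component to $F$. An Euler tour of the doubled component visits its leaves in a cyclic order $x_1,\dots,x_t$. The tour splits into routes from $x_i$ to $x_{i+1}$, with indices modulo $t$. Each link lies on exactly two of these routes.

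List the edges of the trace from $x_i$ to $x_{i+1}$ in order as $c_1,\dots,c_q$. Let $m$ be the smaller of $q-1$ and the number of edges traversed upward. If $m\ge1$, create the hook $(c_1,\dots,c_m;c_{m+1})$ with this route. Thus, whenever a trace enters a vertex by a child edge $c$ and leaves by $c'$, we create the arc $c\to c'$.

We claim that if $c$ and $a$ are connected in $H_v(K)$, then $c$ reaches $a$ or $e_v$ along the new arcs. It suffices to prove this when $c$ and $a$ are distinct edges of one $T_h$. Then $v$ is not a leaf of $T_h$. The traces for $h$ concatenate to a closed walk that uses every edge of $T_h$ and visits $v$ only in the interiors of traces. After leaving $v$ by an edge, the walk next returns to $v$ by the same edge. So the pairs (entering edge, leaving edge) at $v$ form a closed directed walk through all of $E(T_h)\cap\delta(v)$. Each pair is a new arc unless its tail is $e_v$. This proves the claim.

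Delete the hooks in $\operatorname{drop}(K)$. Every child edge at an internal vertex still reaches an earlier edge, either by its old arc or by the claim. By induction along the order, the family is rooted. Apply Lemma 5, keep the routes of the surviving hooks, and delete every $f$ with $n_f=0$. The result is a state.

The new links contribute at most $\frac32w(K)$ to the potential. For $n\in\{1,2\}$ and $0\le j\le n$, we have $\varphi(n)-\varphi(n-j)\ge j/n$. Hence deleting $\operatorname{drop}(K)$ lowers the contribution of the old links by at least $\bar w(\operatorname{drop}(K))$. Applying Lemma 5 does not increase any $n_f$. ∎

Call $K$ **thin** if each vertex of $T$ lies in at most $\kappa$ of the subtrees $T_h$, $h\in K$.

**Lemma 8.** A thin set of maximum gain can be found in polynomial time.

*Proof.* Label each vertex $v$ with a set $K_v$ of at most $\kappa$ hyper-links whose subtrees contain $v$. Label each edge $c\neq\rho$ with a bit $b_c$, stored at its lower end. Impose three constraints:

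1. For each edge $c=vv'$, the sets $K_v$ and $K_{v'}$ contain the same hyper-links $h$ with $c\in T_h$.
2. If $c$ and $p(c)$ lie in the same body, then $b_c=b_{p(c)}$.
3. If $b_c=1$ and $v$ is the upper end of $c$, then $K_v$ serves $c$.

Each $T_h$ is connected. So constraint 1 says exactly that there is a thin set $K$ with $K_v=\{h\in K:v\in T_h\}$ for all $v$. Constraints 2 and 3 then say that the bits mark the bodies of a subset of $\operatorname{drop}(K)$.

Collect $\bar w(u)b_c$ at the highest edge $c$ of the body of each hook $u$. Pay $\frac32w(h)$ at the highest vertex of each chosen $T_h$. The maximum total is the maximum gain. Each vertex has polynomially many labels, and each constraint involves only a vertex and its parent. Bottom-up dynamic programming therefore finds an optimal labelling. ∎

### 3.3 The algorithm

Section 4 proves the following theorem.

**Theorem 9 (Decomposition).** For every state there are thin sets $K_1,\dots,K_s\subseteq\mathcal H$, with $s\le|\mathcal H|$, such that
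$$\sum_j w(K_j)\le(1+\eta)w(O),\qquad \sum_j\bar w(\operatorname{drop}(K_j))\ge(1-\eta)\bar w(U).$$

*Proof of Theorem 2.* Start with the state that has, for each $c\ne\rho$, the hook $(c;p(c))$ with the virtual link $\{c,p(c)\}$ as its route. While some thin set has gain greater than $\eta\,w(F)/|\mathcal H|$, find one by Lemma 8 and apply Lemma 7. Finally, apply Lemma 6.

Initially $\Phi\le|E(T)|\,w(L)$. Each iteration multiplies $\Phi$ by at most $1-2\eta/(3|\mathcal H|)$. Also, $2\Phi$ is a nonnegative integer, and the loop stops if $\Phi=0$. So the number of iterations is polynomial. Every state has polynomial size, since it has fewer than $|E(T)|$ routes.

At termination, summing the gains of the sets in Theorem 9 and using (1) gives
$$(1-\eta)w(F)-\tfrac32(1+\eta)^2\,\mathrm{OPT}\le\eta\,w(F).$$
Since $\eta\le1/10$,
$$w(F)\le\frac{3(1+\eta)^2}{2(1-2\eta)}\,\mathrm{OPT}\le(1.5+8\eta)\,\mathrm{OPT}\le(1.5+\varepsilon)\,\mathrm{OPT}.\qquad∎$$

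## 4. Proof of the decomposition theorem

Fix a state and its orders.

### 4.1 Bundles and the auxiliary tree

The *apex* of a hyper-link $h$ is the highest vertex of $T_h$. Let $\operatorname{top}(h)$ be the set of edges of $T_h$ at its apex.

For a vertex $v$, consider the hypergraph on the child edges at $v$ whose hyperedges are the sets $\operatorname{top}(h)$ for $h\in O$ with apex $v$. Its connected components are the **bundles at $v$**. A bundle $B$ has a set $N_B$ of child edges and a set $O_B$ of hyper-links. The earliest edge of $N_B$ is the **leader** of $B$.

Each edge lies in exactly one $N_B$, and each member of $O$ lies in exactly one $O_B$. If $O_B=\emptyset$, then $N_B$ is a single edge. Otherwise every edge of $N_B$ lies in $\operatorname{top}(h)$ for some $h\in O_B$.

We build a tree $T'$ from $T$. For each bundle $B$ at $v$, add a vertex $v_B$ and a new edge $s_B=vv_B$, called the **stem** of $B$. Move the upper end of every edge in $N_B$ from $v$ to $v_B$. Edges of $T$ keep their names in $T'$.

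For $h\in O_B$, let $T'_h$ be the minimal subtree of $T'$ containing the edges of $T_h$. Its highest vertex is $v_B$. It contains a stem $s_A$ exactly when $T_h$ contains an edge of $N_A$ together with that edge's parent.

If $O_B\ne\emptyset$, put $T'_B=\bigcup_{h\in O_B}T'_h$. This is a subtree with highest vertex $v_B$. It represents the whole bundle as one hyper-link.

For $u\in U$, let $P_u$ consist of the body of $u$ and the stems of all bundles whose leaders lie in that body. A path is *vertical* if it joins a vertex to one of its ancestors.

**Lemma 10.** The sets $P_u$ are pairwise edge-disjoint vertical paths of $T'$. Each of their edges lies in some $T'_B$.

*Proof.* If $c$ and $p(c)$ lie in the body of $u$, then $c$ is a leader by (O2). So the stem between them belongs to $P_u$. The only other stem that can belong to $P_u$ is the one directly above the body. Thus $P_u$ is a vertical path. The paths are edge-disjoint because the bodies are disjoint and each bundle has one leader.

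Neither $\rho$ nor the stem above it lies on any $P_u$. So consider a bundle $A$ at an internal vertex $v$. By (1), each edge of $N_A$ lies in some $T_h$ with $h\in O$. Also by (1), some $h\in O$ contains an edge of $N_A$ and an edge of $\delta(v)\setminus N_A$. By the definition of a bundle, the apex of this $h$ is not $v$. Hence $e_v\in T_h$, and so $s_A\in T'_h$. ∎

### 4.2 Chains of bundles

The next lemma is the hyper-link decomposition of [RZZ23], which extends [CN13, TZ21]. We need its forest structure explicitly, so we give a full proof. Only bundles with $O_B\neq\emptyset$ take part.

**Lemma 11.** There are a set $U'\subseteq U$ with $\bar w(U')\ge(1-1/k)\bar w(U)$ and, for each $u\in U'$, a *chain* of bundles $B_1,\dots,B_m$, with the following properties.

**(a)** Each $T'_{B_i}$ contains an edge of $P_u$, and together they cover $P_u$. The subtree $T'_{B_1}$ contains the highest edge of $P_u$. For $i\ge2$, the stem $s_{B_i}$ lies in both $P_u$ and $T'_{B_{i-1}}$.

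**(b)** Call $B_{i-1}$ the *predecessor* of $B_i$. Each bundle receives a predecessor from at most one chain, and the predecessor pairs form a forest $D$.

**(c)** Each vertex of $T'$ lies in $T'_B$ for at most $2k$ bundles $B$ of any one component of $D$.

*Proof.* **Chains.** For each $u\in U$, choose a cover of $P_u$ by subtrees $T'_B$ in which the highest vertex $v_B$ is as low as possible. Subject to this, make the cover inclusion-minimal.

Number the edges of $P_u$ downward from 1. Each member of the cover contains an interval of these edges. By minimality, the members can be listed as $B_1,\dots,B_m$ so that their intervals $[\alpha_i,\beta_i]$ satisfy
$$1=\alpha_1<\dots<\alpha_m,\qquad \alpha_{i+1}\le\beta_i+1,\qquad \alpha_{i+2}\ge\beta_i+2.$$
For $i\ge2$, the subtree $T'_{B_i}$ contains edge $\alpha_i$ but not the edge above it. So edge $\alpha_i-1$ is $s_{B_i}$, and it lies in $[\alpha_{i-1},\beta_{i-1}]$. This proves (a). Moreover, the vertices $v_{B_1},\dots,v_{B_m}$ strictly descend, and
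$$v_{B_j}\notin T'_{B_i}\quad\text{whenever }j\ge i+2.\tag{2}$$

A bundle $B$ can receive a predecessor only from the unique $u$ with $s_B\in P_u$. Its predecessor has a strictly higher top vertex. So the predecessor pairs of all chains form a rooted forest $D_0$. Colour each pair by its hook $u$. We will obtain $D$ by deleting colours, which gives (b).

**Claim 1.** Let $A$ be the predecessor of $B$. If $v_C$ lies strictly between $v_A$ and $v_B$, and $v_B\in T'_C$, then $C$ has no predecessor.

Let $u$ be the colour of the pair $AB$, and let $t$ be the highest vertex of $P_u$. Suppose $v_C$ is at or above $t$. Then $A=B_1$ and $B=B_2$ in the chain of $u$. Replacing $A$ by $C$ gives a cover whose highest vertex is lower, a contradiction.

So $v_C$ is strictly below $t$, and $s_C\in P_u$. Only the chain of $u$ could give $C$ a predecessor. But $C$ is not in that chain, since $A$ and $B$ are consecutive in it. This proves Claim 1.

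**Claim 2.** Let $x$ be a vertex of $T'$. Within one component of $D_0$, the bundles whose subtrees contain $x$ lie on one path toward the root of that component.

Let $B\ne C$ be two such bundles. Both $v_B$ and $v_C$ lie on the path from $r$ to $x$, so assume that $v_C$ is above $v_B$. We show that $C$ is an ancestor of $B$ in $D_0$. This is clear if $C$ is the root of the component, so assume that $C$ has a predecessor.

Follow predecessors from $B$ until first reaching a bundle $A$ with $v_A$ at or above $v_C$. This happens at the root at the latest. Let $B'$ be the bundle just before $A$. Then $v_{B'}$ lies on the path from $v_C$ to $x$, so $v_{B'}\in T'_C$. By Claim 1, $v_A$ is not strictly above $v_C$. Thus $A=C$, proving Claim 2.

**Deleting colours.** Label each $u\in U$ as follows. If the first bundle of its chain has no predecessor, its label is 0. Otherwise, let $u'$ be the hook that gave this bundle its predecessor, and set $\operatorname{label}(u)=\operatorname{label}(u')+1$. This is well defined, because the first bundle of $u'$ has a strictly higher top vertex.

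Remove the residue class of labels modulo $k$ that has the least $\bar w$-weight. Let $U'$ be the remaining hooks, and let $D$ keep only the pairs with colours in $U'$. Then $\bar w(U')\ge(1-1/k)\bar w(U)$.

Along a path toward a root of $D_0$, the colour changes only on reaching the first bundle of the current chain. At that point the label decreases by exactly one. So a path toward a root of $D$ consists of at most $k-1$ single-colour segments.

Each segment consists of consecutive members of one chain, and at most two of them have subtrees containing $x$. Indeed, if $T'_{B_i}$ and $T'_{B_j}$ both contain $x$ and $i<j$, then $v_{B_j}\in T'_{B_i}$. By (2), this forces $j=i+1$. Together with Claim 2, this bounds the count in (c) by $\max\{1,2(k-1)\}\le 2k$. ∎

### 4.3 Splitting a bundle

A bundle may contain arbitrarily many hyper-links through one vertex. The next lemma splits it into small clusters. It also lets each edge of $N_B$ request one hyper-link for its cluster, which will be needed to serve the lower part of that edge's hook.

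**Lemma 12.** Let $B$ be a bundle at $v$ with $O_B\ne\emptyset$. Suppose each edge $c$ of a set $W\subseteq N_B$ *requests* a hyper-link $q(c)\in O_B$ with $c\in\operatorname{top}(q(c))$. Let $y\in N_B$ be a specified *gate*. Then there is a list of at most $|O_B|$ subsets of $\mathcal H$, called *clusters*, with the following properties.

**(a)** Each cluster has at most $\gamma$ members. Each member belongs to $O_B$ or is a virtual link between two edges of $N_B$.

**(b)** Every member of $O_B$ lies in some cluster, and the clusters have total cost at most $(1+\eta)w(O_B)$.

**(c)** Each $c\in W$ has a cluster $C(c)$ containing $q(c)$. In $H_v(C(c))$, the edge $c$ is connected to $y$ if $c$ is the leader, and to an earlier edge otherwise.

*Proof.* **Levels.** Choose $\xi\in[0,1)$ uniformly at random. For $h\in O_B$ with $w(h)>0$, let $\tau(h)$ be the largest number of the form $\Lambda^{j+\xi}$, $j\in\mathbb Z$, that is at most $w(h)$. If $w(h)=0$, put $\tau(h)=0$. Then
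$$\mathbb E[\tau(h)]=w(h)\int_0^1\Lambda^{-t}\,dt\le \frac{w(h)}{\ln\Lambda}.$$
We can therefore fix $\xi$ so that
$$\sum_{h\in O_B}\tau(h)\le\frac{\eta}{4g}\,w(O_B).\tag{3}$$
Call $\tau(h)$ the *level* of $h$. A hyper-link of level $\tau$ costs at most $\Lambda\tau$. A hyper-link of any lower level costs at most $\tau$.

For each level $\tau$ that occurs, we consider two kinds of subsets of $N_B$:

- An *atom* is a component formed by the hyper-links of level below $\tau$.
- A *molecule* is a component formed by the hyper-links of level at most $\tau$ that includes a hyper-link of level exactly $\tau$.

By Lemma 4, a virtual link inside an atom costs at most $\tau$, and one inside a molecule costs at most $\Lambda\tau$.

A hyper-link $h$ *touches* an atom if $\operatorname{top}(h)$ meets it. Each hyper-link touches at most $g$ atoms. Every atom of a molecule is touched by a hyper-link of level $\tau$.

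**Pieces.** Fix a molecule $M$ at level $\tau$. Form a graph on its hyper-links of level $\tau$ by joining, for each atom, the hyper-links that touch it in a path. This graph is connected and has maximum degree at most $2g$.

If it has fewer than $\Lambda$ vertices, take it as one *piece*. Otherwise split it into connected pieces, each with between $\Lambda$ and $3g\Lambda$ vertices, as follows. Root a spanning tree. While at least $\Lambda$ vertices remain, cut off a minimal descendant subtree with at least $\Lambda$ vertices. Such a subtree has at most $1+2g(\Lambda-1)$ vertices. Add the fewer than $\Lambda$ leftover vertices to the last subtree cut off.

The pieces, over all levels and molecules, partition $O_B$. We turn each piece into a cluster in four steps. Below, $Q$ denotes a piece, $\tau$ its level and $M$ its molecule. A virtual link from an edge to itself is omitted.

**Step 1.** For each $h\in Q$ and each $a\in\operatorname{top}(h)$, add the virtual link from $a$ to the earliest edge of its atom. This adds at most $g|Q|$ links, each of cost at most $\tau$.

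Since $Q$ is connected, the cluster now connects all the sets $\operatorname{top}(h)$, $h\in Q$, and the earliest edges of all atoms that $Q$ touches. Call the component containing them the *core*.

Any edge of $M$ can be joined to the core by at most one virtual link of cost at most $|Q|\tau$. If $|Q|\ge\Lambda$, join it to any edge of the core. Otherwise $Q$ is the only piece of $M$ and touches every atom of $M$, so join the edge to the earliest edge of its own atom.

**Step 2.** Join the earliest edge of $M$ to the core in this way.

**Step 3.** Consider each $c\in W$ other than the leader. Take the least level $\tau\ge\tau(q(c))$ such that the hyper-links of level at most $\tau$ connect $c$ to an earlier edge. This level exists because $O_B$ connects $c$ to the leader. Let $M$ be the molecule containing $c$ at this level.

- If $\tau=\tau(q(c))$, let $C(c)$ be the cluster of the piece containing $q(c)$.
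- If $\tau>\tau(q(c))$, then $c$ is the earliest edge of its atom, by the minimality of $\tau$. Choose a piece of $M$ that touches this atom, let $C(c)$ be its cluster, and add $q(c)$ to that cluster. This costs at most $\tau$.

In both cases $C(c)$ contains $q(c)$. Its core contains $c$ and the earliest edge of $M$, which is earlier than $c$. The cluster of a piece $Q$ receives at most one addition per atom it touches, so at most $g|Q|$ additions in this step.

**Step 4.** At the highest level $\tau$, the only molecule is $N_B$. By Step 2, every core at this level contains the leader.

Suppose the leader $c$ lies in $W$. If $q(c)$ has level $\tau$, let $C(c)$ be the cluster of its piece. Otherwise let $C(c)$ be any cluster of level $\tau$ and add $q(c)$ to it, at cost at most $\tau$. In either case, join $y$ to the core of $C(c)$ as described in Step 1. Now (c) holds.

**Size and cost.** The cluster of $Q$ has at most
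$$(2g+1)|Q|+3\le4g|Q|\le\gamma$$
members. Its additions cost at most $(2g+3)|Q|\tau\le4g\sum_{h\in Q}\tau(h)$. Summing over the pieces and using (3) gives (b). ∎

### 4.4 Assembling the thin sets

*Proof of Theorem 9.* Take $U'$, the chains and the forest $D$ from Lemma 11.

**Requests and gates.** Let $u\in U'$ have chain $B_1,\dots,B_m$. For each $i$, choose $h_i\in O_{B_i}$ such that $T'_{h_i}$ contains the lowest edge of $T'_{B_i}\cap P_u$. The subtree $T'_{h_i}$ also contains $v_{B_i}$, so it contains all of $T'_{B_i}\cap P_u$. Hence $T'_{h_1},\dots,T'_{h_m}$ cover $P_u$.

The body of $u$ contains at most one edge of $N_{B_i}$. If it contains such an edge $c$, then $c\in T'_{B_i}\cap P_u$, so $c\in\operatorname{top}(h_i)$. Let $c$ request $q(c)=h_i$. Bodies are disjoint, so each edge makes at most one request.

For $i=1$, such an edge $c$ is not the leader. Otherwise $s_{B_1}\in P_u$, and $T'_{B_1}$ could not contain the highest edge of $P_u$.

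For $i\ge2$ we have $s_{B_i}\in P_u$. So the body does contain an edge of $N_{B_i}$, namely the leader. Also $s_{B_i}\in T'_{h_{i-1}}$. Hence $T_{h_{i-1}}$ contains some $y\in N_{B_i}$ together with $p(y)$. Make $y$ the gate of $B_i$.

By Lemma 11(b), no bundle is given two gates. Give all other bundles arbitrary gates. Apply Lemma 12 to every bundle with $O_B\ne\emptyset$.

**Clusters that drop a hook.** For $u$ as above, define $C_i=C(c)$ if the body of $u$ contains an edge $c\in N_{B_i}$. Otherwise $i=1$, and we let $C_1$ be any cluster of $B_1$ containing $h_1$. In all cases $h_i\in C_i$.

We claim that $C_1\cup\dots\cup C_m$ serves every edge $c$ in the body of $u$. Choose $i$ with $c\in T_{h_i}$. There are three cases.

- If $c\notin N_{B_i}$, then $c\notin\operatorname{top}(h_i)$. So $T_{h_i}$ also contains the earlier edge $p(c)$.
- If $c\in N_{B_i}$ and $i=1$, then $c$ is not the leader. So $C_1$ connects it to an earlier edge.
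- If $c\in N_{B_i}$ and $i\ge2$, then $c$ is the leader. So $C_i$ connects it to the gate $y$, and $h_{i-1}\in C_{i-1}$ connects $y$ to $p(y)=p(c)$.

This proves the claim.

**The sets $K_j$.** Form a graph on all clusters by joining $C_{i-1}$ to $C_i$, for every $u\in U'$ and every $i\ge2$. For each component of this graph, let $K_j$ be the union of its clusters.

There are at most $|O|\le|\mathcal H|$ components. By Lemma 12(b), their total cost is at most $(1+\eta)w(O)$. By the claim, every $u\in U'$ lies in some $\operatorname{drop}(K_j)$. Therefore
$$\sum_j\bar w(\operatorname{drop}(K_j))\ge\bar w(U')\ge(1-\eta)\bar w(U).$$

**Thinness.** Map each cluster to its bundle. Distinct edges of the cluster graph map to distinct edges of $D$. A path of clusters therefore maps to a walk in the forest $D$ with no repeated edge, and such a walk is a path. It follows that the clusters of one component belong to *distinct* bundles. These bundles span a subtree of $D$, and clusters of adjacent bundles in this subtree are adjacent.

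Fix a component and a vertex $v$ of $T$. Suppose a cluster of this component, belonging to the bundle $B$, has a member $h$ with $v\in T_h$. Then either $e_v\in T_h$ or $v$ is the apex of $h$.

- Suppose $e_v\in T_h$. By Lemma 12(a), every edge of $T_h$ lies in $T'_B$, so $v\in T'_B$. By Lemma 11(c), at most $2k$ clusters are of this kind. Together they have at most $2k\gamma$ members.
- Suppose $v$ is the apex of $h$. Then $B$ is a bundle at $v$. Unless $B$ is the root of the subtree of $D$, its cluster is adjacent to a cluster of its predecessor. That cluster has a member containing both $e_v$ and the gate of $B$. By the first case, there are at most $2k\gamma$ members containing $e_v$, and each has at most $g$ edges at $v$. Different bundles have different gates. So at most $2k\gamma g+1$ clusters are of this kind.

Thus at most $\gamma(2k+2k\gamma g+1)=\kappa$ members of $K_j$ have subtrees containing $v$. Every $K_j$ is thin. ∎

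This completes the proofs of Theorems 1 and 2.

## References

- **[AHS23]** H. Angelidakis, D. Hyatt-Denesik, L. Sanità. Node connectivity augmentation via iterative randomized rounding. *Math. Programming*, 2023.
- **[BD97]** A. Borchers, D.-Z. Du. The k-Steiner ratio in graphs. *SIAM J. Comput.* 26, 1997.
- **[CDKS26]** V. Cohen-Addad, M. Drygala, N. Klein, O. Svensson. A strong linear programming relaxation for weighted tree augmentation. arXiv:2603.29582, 2026.
- **[CN13]** N. Cohen, Z. Nutov. A (1+ln 2)-approximation algorithm for minimum-cost 2-edge-connectivity augmentation of trees with constant radius. *Theoret. Comput. Sci.*, 2013.
- **[DW71]** S. E. Dreyfus, R. A. Wagner. The Steiner problem in graphs. *Networks* 1, 1971.
- **[ET76]** K. P. Eswaran, R. E. Tarjan. Augmentation problems. *SIAM J. Comput.* 5, 1976.
- **[FJ81]** G. N. Frederickson, J. JáJá. Approximation algorithms for several graph augmentation problems. *SIAM J. Comput.* 10, 1981.
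- **[FJW06]** L. Fleischer, K. Jain, D. P. Williamson. Iterative rounding 2-approximation algorithms for minimum-cost vertex connectivity problems. *J. Comput. Syst. Sci.* 72, 2006.
- **[HJS23]** D. Hyatt-Denesik, A. Jabal Ameli, L. Sanità. Finding almost tight witness trees. ICALP 2023.
- **[HZ23]** D. Hathcock, M. Zlatin. Approximation algorithms for Steiner connectivity augmentation. arXiv:2308.08690, 2023.
- **[KKL04]** G. Kortsarz, R. Krauthgamer, J. R. Lee. Hardness of approximation for vertex-connectivity network design problems. *SIAM J. Comput.* 33, 2004.
- **[KT93]** S. Khuller, R. Thurimella. Approximation algorithms for graph augmentation. *J. Algorithms* 14, 1993.
- **[N24]** Z. Nutov. 2-node-connectivity network design. *Theoret. Comput. Sci.*, 2024. Preliminary version in WAOA 2020.
- **[RZZ23]** R. Ravi, W. Zhang, M. Zlatin. Approximation algorithms for Steiner tree augmentation problems. SODA 2023. arXiv:2207.07983.
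- **[TZ21]** V. Traub, R. Zenklusen. A better-than-2 approximation for weighted tree augmentation. FOCS 2021.
- **[TZ22]** V. Traub, R. Zenklusen. Local search for weighted tree augmentation and Steiner tree. SODA 2022.
- **[TZ23]** V. Traub, R. Zenklusen. A (1.5+ε)-approximation algorithm for weighted connectivity augmentation. STOC 2023.
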